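\documentclass[a4paper,11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{assump}{Assumption}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{{\bf 1}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\near}{\mathrm{near}}
\newcommand{\far}{\mathrm{far}}
\newcommand{\eps}{\varepsilon}

\title{A statistical approach to propagation of chaos for the\\ doubly parabolic Keller-Segel model in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove propagation of chaos for the singular, non-Markovian particle system associated with the parabolic-parabolic Keller-Segel equation in the plane. The chemotactic sensitivity is arbitrary, and the result holds on every time interval on which the equation has a bounded solution. The rate is $N^{-1/2}$ up to a logarithmic factor. It is uniform in the cutoff and persists when the cutoff is removed. Without cutoff, the best earlier result we know, due to Fournier and Toma\v sevi\'c \cite{FT23}, is convergence along subsequences for small sensitivity. Our proof views the force on a particle as a kernel estimator and controls it by Bernstein inequalities, transferred from independent samples by a change of probability in the spirit of \cite{HL23}.
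\end{abstract}

\section{Introduction}

\subsection{Motivation}

Fix a horizon $T>0$, parameters $\chi,\theta>0$ and $\lambda\geq0$, a probability density $\rho_0$ on $\R^2$ and a function $c_0:\R^2\to\R$. The doubly parabolic Keller-Segel system \cite{KS70}
\begin{equation}\label{KS}
\begin{cases}
\partial_t\rho=\Delta\rho-\chi\,\mathrm{div}(\rho\nabla c),\\
\theta\,\partial_tc=\Delta c-\lambda c+\rho,
\end{cases}
\end{equation}
started from $(\rho_0,c_0)$, describes cells with density $\rho$ that diffuse and climb the gradient of a chemical $c$ which they produce themselves. Our aim is to derive \eqref{KS} from the motion of $N$ cells with their true singular interaction, for every $\chi$, and to quantify the error.\\

Set $G_u(x)=(4\pi u)^{-1}\exp(-\lambda u/\theta-\theta|x|^2/4u)$. Solving the second equation gives
\begin{equation}\label{field}
v_t:=\chi\nabla c_t=b^0_t+\int_0^tH^0_{t-s}\star\rho_s\,ds,\qquad H^0_u=\chi\nabla G_u,\qquad b^0_t=\chi\theta\,G_t\star\nabla c_0,
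\end{equation}
where $\star$ is convolution in space. Following Talay and Toma\v sevi\'c \cite{TT20,Tom21}, we regard $\rho_t$ as the law at time $t$ of the nonlinear process
\begin{equation}\label{nonlinear}
d\bar X_t=v_t(\bar X_t)dt+\sqrt2\,dW_t,\qquad\bar X_0\sim\rho_0.
\end{equation}
The corresponding particle system, driven by independent planar Brownian motions $W^i$, is
\begin{equation}\label{system}
dX^i_t=\Big(b^0_t(X^i_t)+\frac1{N-1}\sum_{j\neq i}\int_0^tH^0_{t-s}(X^i_t-X^j_s)\,ds\Big)dt+\sqrt2\,dW^i_t,\qquad1\leq i\leq N.
\end{equation}
Each particle is attracted by the whole past of the others. Moreover, the force exerted by a particle at rest at a small distance $|x|$ is of order $|x|^{-1}$. This singularity is critical for Brownian scaling and is not square integrable.\\

Particle approximations of \eqref{KS} with a smoothed interaction go back to Stevens \cite{Ste00}, see also \cite{BF17} for a fixed smoothing and \cite{CWY22} for a logarithmic cutoff. In dimension one, Jabir, Talay and Toma\v sevi\'c \cite{JTT18} proved propagation of chaos without smoothing. In the plane, the closest work to ours is that of Fournier and Toma\v sevi\'c \cite{FT23}. For $\chi$ below an explicit threshold and very general initial data, they construct a weak solution of \eqref{system}, prove tightness of its empirical measure, and show that limit points solve \eqref{KS} in a weak sense. This leaves three questions: whether the whole sequence converges to a deterministic limit, at what rate, and whether $\chi$ needs to be small. To our knowledge they have remained open. We answer all three for bounded initial densities.

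Much more is known for Markovian systems. For the parabolic-elliptic model ($\theta=0$) we mention \cite{FJ17,BJW23,Tar24}, where the symmetry or the gradient structure of the instantaneous force is essential. Memory destroys both. The results \cite{Tom23,HRZ24,CRT26} need no such structure, but their integrability conditions exclude $|x|^{-1}$ in the plane.\\

Our starting point is an idea of Hoffmann and Liu \cite{HL23}, which builds on Lacker \cite{Lac18} and on Della Maestra and Hoffmann \cite{DMH22}. For a Lipschitz interaction, they compare the particles with independent copies by Girsanov's theorem. The cost of this comparison is estimated by conditioning on one particle, and it is absorbed by cutting $[0,T]$ into short intervals. The outcome is a Bernstein inequality for the interacting sample. It involves the variance of the test function rather than its Lipschitz norm, so it applies to kernel estimators with a small bandwidth. Now the force in \eqref{system} is itself a kernel estimator of $v_t$, with all bandwidths down to zero. We therefore use Bernstein inequalities to pay for the very change of probability that produces them.

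\subsection{Results and organisation of the paper}

Sections \ref{sec:assumptions} and \ref{sec:construction} contain the assumptions and a regularised version of \eqref{system}, whose cutoff $\eps$ may be arbitrarily small compared with any function of $N$. Our main result is Theorem \ref{thm:main}. Outside an event of probability of order $N^{-1}(\log N)^{16}$, all the particles stay within distance $N^{-2}$ of a system whose \emph{total} relative entropy with respect to $N$ independent copies of \eqref{nonlinear} is at most of order $(\log N)^8$. Corollary \ref{cor:chaos} deduces propagation of chaos on path space at the rate $N^{-1/2}(\log N)^4$. Corollary \ref{cor:kde} shows that $\rho_t(x)$ can be estimated from the particles almost as well as from an independent sample. Theorem \ref{thm:nocutoff} extends these statements to \eqref{system} itself.\\

The proof splits the force at the interparticle distance $r\approx N^{-1/2}$. For the far part, we prove a Bernstein inequality in $L^2(dt)$ whose variance term does not depend on $r$ (Proposition \ref{prop:bernstein}). For the near part, we use the two It\^o computations and the interpolation argument of \cite{FT23}, with three changes (Lemma \ref{lem:near}). First, they are carried out on time slices of length $r^2$. Second, smallness of $\chi$ is replaced by smallness of the mass in balls of radius of order $r$, as in the concentration criteria known for the equation \cite{NSS00}. Third, we bound the force in $L^p$ with $p=2-1/\log N$. This amounts to an $L^2$ bound on the force truncated at level $N^3$, while the discarded part moves the particles by less than $N^{-2}$. The loop is closed by a second inequality of Bernstein type, for the local masses (Proposition \ref{prop:mass}). The exponential moments used in \cite{HL23} are not available here, and we use the entropy inequality in their place. All proofs are gathered in Section \ref{sec:proofs}.

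\section{Main results}

\subsection{Notation and assumptions}\label{sec:assumptions}

We write $|\cdot|_{L^p}$ and $|\cdot|_\infty$ for Lebesgue norms, $\mathcal L(Y)$ for the law of $Y$, and $\Ent(\mu\,|\,\nu)=\int\log\frac{d\mu}{d\nu}\,d\mu$ for relative entropy. The space $\mathcal C=C([0,T];\R^2)$ and its powers carry the uniform norm, with the maximum over components. We set $g_t(x)=(4\pi t)^{-1}e^{-|x|^2/4t}$.

\begin{assump}\label{A1}
The density $\rho_0$ is bounded and $\int|x|\rho_0(x)dx<\infty$. The gradient $\nabla c_0$ is bounded and Lipschitz continuous.
\end{assump}

\begin{assump}\label{A2}
System \eqref{KS} has a bounded mild solution on $[0,T]$: there is $\rho\in L^\infty([0,T];L^1\cap L^\infty)$ such that, with $v$ given by \eqref{field},
\begin{equation}\label{mild}
\rho_t=g_t\star\rho_0-\int_0^t\mathrm{div}\big(g_{t-s}\star(v_s\rho_s)\big)ds.
\end{equation}
\end{assump}

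By a contraction argument, Assumption \ref{A1} implies Assumption \ref{A2} for small $T$, whatever $\chi$ is. Assumption \ref{A2} thus only asks that $T$ precede the blow-up time. Under suitable conditions on the data, solutions are global when $\chi<8\pi$ \cite{CC08,Miz13}, and for any $\chi$ when $\theta$ is large \cite{BGK15}.

Since $|H^0_u|_{L^1}\lesssim u^{-1/2}$ and $|\nabla H^0_u|_{L^1}\lesssim u^{-1}$, the field $v$ is bounded and log-Lipschitz in space. Hence \eqref{nonlinear} has a unique solution for every driving path. We write $\bar P=\mathcal L(\bar X)$ for its law on $\mathcal C$. For given $v$, equation \eqref{mild} is linear and has a unique solution in $L^\infty([0,T];L^1)$ by Gronwall's lemma. It follows that $\bar X_t$ has density $\rho_t$.

\subsection{Construction of the particle system}\label{sec:construction}

For $\eps\in(0,1]$, $u\geq0$ and $x\in\R^2$, set
$$q=q(u,x)=\eps+u+\tfrac18|x|^2.$$

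\begin{assump}\label{A3}
The continuous functions $H^\eps,b^\eps:[0,T]\times\R^2\to\R^2$ are such that $H^\eps$ is $C^1$ in space and, for a constant $A$ independent of $\eps$,
$$|H^\eps_u(x)|\leq Aq^{-3/2},\qquad|\nabla H^\eps_u(x)|\leq Aq^{-2},\qquad\int_0^T|H^\eps_u-H^0_u|_{L^1}du+|b^\eps-b^0|_\infty\leq A\sqrt\eps.$$
The function $b^\eps$ is bounded by $A$ and $A$-Lipschitz in space. As $\eps\to0$, we have $H^\eps\to H^0$ uniformly on $[a,T]\times\R^2$ for every $a>0$.
\end{assump}

Examples are $H^\eps_u=H^0_{u+\eps}$ or $H^\eps_u=u^2(u+\eps)^{-2}H^0_u$, together with $b^\eps_t=b^0_t$ or $b^\eps_t=b^0_{t+\eps}$.

\begin{defi}
The regularised system $X=X^{N,\eps}=(X^1,\ldots,X^N)$ is the solution of \eqref{system} with $(b^\eps,H^\eps)$ in place of $(b^0,H^0)$. The initial positions are independent with density $\rho_0$, and independent of the $W^i$.
\end{defi}

Its drift is bounded and Lipschitz in the path, so there is a unique strong solution. Below, $C$ and the $\kappa_i$ are constants that depend only on $\chi,\theta,\lambda,T,A,\rho_0,c_0$ and $\sup_{t\leq T}|\rho_t|_\infty$, unless stated otherwise. They never depend on $N$ or $\eps$.

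\subsection{Convergence results}

\begin{theorem}\label{thm:main}
Grant Assumptions \ref{A1}, \ref{A2} and \ref{A3}. Let $N\geq2$ and $0<\eps\leq N^{-1}$. On the probability space of $X=X^{N,\eps}$ there is an exchangeable family $\widehat X=(\widehat X^1,\ldots,\widehat X^N)$ of continuous processes such that
\begin{equation}\label{main1}
\Ent\big(\mathcal L(\widehat X)\,|\,\bar P^{\otimes N}\big)\leq\kappa_1(\log N)^8
\end{equation}
and
\begin{equation}\label{main2}
\PP\Big(\max_{1\leq i\leq N}\sup_{t\leq T}|X^i_t-\widehat X^i_t|>N^{-2}\Big)\leq\kappa_1\frac{(\log N)^{16}}N.
\end{equation}
\end{theorem}

\begin{coro}\label{cor:chaos}
Let $X$ be as in Theorem \ref{thm:main} and $1\leq k\leq N$. If $\Phi:\mathcal C^k\to[-1,1]$ and $\varphi:\mathcal C\to[-1,1]$ are $1$-Lipschitz, then
$$\Big|\E\big[\Phi(X^1,\ldots,X^k)\big]-\int\Phi\,d\bar P^{\otimes k}\Big|\leq\kappa_2(\log N)^4\sqrt{\frac kN},$$
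$$\E\Big|\frac1N\sum_{i=1}^N\varphi(X^i)-\int\varphi\,d\bar P\Big|\leq\kappa_2\frac{(\log N)^4}{\sqrt N}.$$
\end{coro}

We comment on these bounds. {\bf 1)} The second rate is optimal up to the logarithm, since an error of order $N^{-1/2}$ is already present at time $0$. We have not tried to optimise the powers of $\log N$. {\bf 2)} The correction $\widehat X$ only removes forces larger than $N^3$. There are none if $\eps\geq4A^2N^{-6}$. In that case the proof gives $X=\widehat X$ with the probability in \eqref{main2}, and the first bound of Corollary \ref{cor:chaos} holds in total variation. {\bf 3)} Neither a sign condition nor a free energy is used. The proof applies unchanged when $\chi$ is an arbitrary real $2\times2$ matrix, which covers repulsive and rotational sensitivities.\\

For a compactly supported Lipschitz kernel $K:\R^2\to\R$ with $\int K=1$, set $K_\eta=\eta^{-2}K(\eta^{-1}\cdot)$ and $\widehat\rho^{\,N,\eta}_t(x)=N^{-1}\sum_{i=1}^NK_\eta(x-X^i_t)$.

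\begin{coro}\label{cor:kde}
Let $X$ be as in Theorem \ref{thm:main}. For $t\in[0,T]$, $x\in\R^2$ and $\eta\in(0,1]$,
$$\E\big[1\wedge|\widehat\rho^{\,N,\eta}_t(x)-\rho_t(x)|\big]\leq|K_\eta\star\rho_t(x)-\rho_t(x)|+\kappa_3\frac{(\log N)^4}{\sqrt{N\eta^2}},$$
where $\kappa_3$ also depends on $K$.
\end{coro}

Up to the logarithm, this is the bias-variance bound for an independent sample.

\subsection{Removal of the cutoff}

For large $\chi$, a positive fraction of the particles might collapse, so we allow solutions to be stopped.

\begin{defi}
A local solution of \eqref{system} is a triple $(X,W,\tau)$ on a filtered probability space with the following properties. The process $W$ is a Brownian motion in $(\R^2)^N$, and $\tau\leq T$ is a stopping time. The process $X$ is continuous, adapted and constant after $\tau$, and $\mathcal L(X_0)=\rho_0^{\otimes N}$. Finally, \eqref{system} holds in integral form on $[0,\tau]$, with almost surely absolutely convergent integrals.
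\end{defi}

\begin{theorem}\label{thm:nocutoff}
Grant Assumptions \ref{A1} and \ref{A2}, and let $N\geq2$.
\begin{enumerate}
\item[(i)] For every $\chi>0$, system \eqref{system} has a local solution with $\PP(\tau<T)\leq\kappa_1N^{-1}(\log N)^{16}$ that satisfies the conclusions of Theorem \ref{thm:main} and Corollaries \ref{cor:chaos} and \ref{cor:kde}.
\item[(ii)] Under Assumption \ref{A3}, the same conclusions hold, on a suitable probability space, for every limit point in law of $X^{N,\eps}$ as $\eps\to0$.
\end{enumerate}
\end{theorem}

Passing to the limit in a regularised system is how global solutions are built in \cite{FT23} for small $\chi$. For our initial data, (ii) shows that such solutions converge to $\bar P$ along the whole sequence. We do not prove uniqueness in law for \eqref{system} at fixed $N$, and we do not treat the measure-valued initial data allowed in \cite{FT23}.

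\section{Proofs}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:main}}

We may assume $N\geq N_0$, where $N_0$ is large and has the same dependence as $C$. Indeed, for $N<N_0$ we take independent solutions of \eqref{nonlinear} for $\widehat X$ and enlarge $\kappa_1$. We abbreviate
$$n=N-1,\qquad\ell=\log N,\qquad p=2-\ell^{-1}\in[\tfrac32,2),\qquad r=\sqrt{T/N},\qquad t_k=kr^2,$$
and $J_k=[t_{k-2},t_{k+1}]\cap[0,T]$ for $0\leq k<N$. Since $N^{1/\ell}=e$, the quantities $r^{-p}$ and $r^{-2}$ are comparable.

We use three classical results.
\begin{itemize}
\item Since $v$ is bounded, the transition density of $\bar X$ from time $s$ to time $t$ is at most $C(t-s)^{-1}$ \cite{Aro68}.
\item (Khasminskii's lemma.) If $f\geq0$ and $\E[\int_s^Tf(t,\bar X_t)dt\,|\,\bar X_s=x]\leq B$ for all $(s,x)$, then $\E\exp\big(\frac1{2B}\int_0^Tf(t,\bar X_t)dt\big)\leq2$.
\item (\cite[Theorem 4]{Ada08}.) Let $\xi_1,\ldots,\xi_n$ be independent, identically distributed and centred in a separable Hilbert space, and let $\bar\xi$ be their mean. Set $\sigma^2=\sup_{|f|\leq1}\E\langle f,\xi_1\rangle^2$. If $B>0$ satisfies $\E\exp(\max_j|\xi_j|/B)\leq2$, then, with a universal constant $C$,
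\begin{equation}\label{adamczak}
\PP\big(|\bar\xi|\geq2\E|\bar\xi|+y\big)\leq\exp\Big(-\frac{ny^2}{4\sigma^2}\Big)+3\exp\Big(-\frac{ny}{CB}\Big),\qquad y\geq0.
\end{equation}
\end{itemize}

\subsubsection*{The corrected system and the change of probability}

Fix a smooth $\vartheta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set $H^\near=H^\eps\,\vartheta(q/r^2)$ and $H^\far=H^\eps-H^\near$. By Assumption \ref{A3},
\begin{equation}\label{split}
|H^\far_u(x)|\leq C(q+r^2)^{-3/2},\qquad|\nabla H^\far_u(x)|\leq C(q+r^2)^{-2},\qquad\int_0^T|H^\near_u|_{L^1}du\leq Cr.
\end{equation}
For $\omega\in\mathcal C^N$, define
$$F^{i,\far}_t(\omega)=\frac1n\sum_{j\neq i}\int_0^tH^\far_{t-s}(\omega^i_t-\omega^j_s)ds,\qquad\Gamma^i_t(\omega)=F^{i,\far}_t(\omega)-\int_0^tH^\far_{t-s}\star\rho_s(\omega^i_t)ds.$$
Let $F^{i,\near}_t$ be the same sum with $H^\near$, evaluated at $\omega=X$. The drift $F^i_t$ of $X^i$ is the sum of $b^\eps_t(X^i_t)$, $F^{i,\far}_t(X)$ and $F^{i,\near}_t$. By \eqref{split},
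\begin{equation}\label{restbound}
|F^i_t-F^{i,\near}_t|\leq Cr^{-1}.
\end{equation}
The displacement due to very large forces and the maximal local mass are
$$R^i_t=\int_0^tF^{i,\near}_s\one_{\{|F^{i,\near}_s|>N^3\}}ds,\qquad M(t)=\sup_{x\in\R^2}\frac1n\mathrm{Card}\{j:|X^j_t-x|\leq4r\}.$$
We set $\tau=T\wedge\tau_1\wedge\cdots\wedge\tau_4$, where
\begin{align*}
\tau_1&=\inf\{t:\max_i|R^i_t|\geq N^{-2}\},&\tau_2&=\inf\{t:M(t)\geq\ell^{-6}\},\\
\tau_3&=\inf\{t:\max_i|\Gamma^i(X-R)|_{L^2(0,t)}\geq\ell^{-4}\},&\tau_4&=\inf\{t:\max_i|X^i_t-R^i_t|\geq N^5\}.
\end{align*}
These are hitting times of closed sets by continuous adapted processes.

We define $\widehat X^i=X^i-R^i$ on $[0,\tau]$, and we let $\widehat X^i$ solve $d\widehat X^i_t=v_t(\widehat X^i_t)dt+\sqrt2\,dW^i_t$ after $\tau$. The family $\widehat X$ is exchangeable, and the event in \eqref{main2} is contained in $\{\tau<T\}$. We can write
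$$d\widehat X^i_t=\big(v_t(\widehat X^i_t)+h^i_t\big)dt+\sqrt2\,dW^i_t,$$
where $h^i$ is bounded and vanishes after $\tau$. For $t<\tau$,
\begin{align*}
h^i_t={}&\Gamma^i_t(\widehat X)+F^{i,\near}_t\one_{\{|F^{i,\near}_t|\leq N^3\}}+\big(b^\eps_t(X^i_t)-b^0_t(\widehat X^i_t)\big)\\
&+\big(F^{i,\far}_t(X)-F^{i,\far}_t(\widehat X)\big)+\int_0^t(H^\far_{t-s}-H^0_{t-s})\star\rho_s(\widehat X^i_t)ds.
\end{align*}
By Assumption \ref{A3} and \eqref{split}, the last three terms are bounded by $C(\sqrt\eps+N^{-2})$, $Cr^{-2}N^{-2}$ and $C(\sqrt\eps+r)$ respectively. Each of these is at most $Cr$. The choice of $p$ gives, for $y\geq0$,
\begin{equation}\label{trunc}
y^2\one_{\{y\leq N^3\}}\leq e^3y^p,\qquad y\one_{\{y>N^3\}}\leq e^3N^{-3}y^p.
\end{equation}
Therefore
\begin{equation}\label{hbound}
|h^i_t|^2\leq\big(3|\Gamma^i_t(\widehat X)|^2+C|F^{i,\near}_t|^p+Cr^2\big)\one_{\{t<\tau\}}.
\end{equation}

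Define $\QQ$ by
$$\frac{d\QQ}{d\PP}=\exp\Big(-\frac1{\sqrt2}\sum_i\int_0^Th^i_t\cdot dW^i_t-\frac14\sum_i\int_0^T|h^i_t|^2dt\Big).$$
By Girsanov's theorem, $\widehat X$ has law $\bar P^{\otimes N}$ under $\QQ$. The relative entropy of $\PP$ with respect to $\QQ$ on $\mathcal F_t$ is
$$\mathcal E(t)=\frac14\,\E\sum_i\int_0^t|h^i_s|^2ds<\infty.$$
So the left-hand side of \eqref{main1} is at most $\mathcal E(T)$. The entropy inequality states that, for bounded $\mathcal F_t$-measurable $\Theta$,
\begin{equation}\label{DV}
\E[\Theta]\leq\mathcal E(t)+\log\E_\QQ[e^\Theta].
\end{equation}

We need three estimates. The first two concern independent particles.

\begin{prop}\label{prop:bernstein}
There is a constant $\kappa_4$ such that, for every $i$, every interval $I\subset[0,T]$ of length $|I|\geq\ell^{-2}$ and every $0\leq y\leq\ell^{-4}$,
$$\QQ\Big(|\Gamma^i(\widehat X)|_{L^2(I)}\geq\kappa_4\ell^{3/2}N^{-1/2}+y\Big)\leq4\exp\Big(-\frac{Ny^2}{\kappa_4|I|^{1/2}}\Big).$$
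\end{prop}

Let $\mathcal Z=\{z\in r\mathbb Z^2:|z|\leq2N^5\}$. For $\omega\in\mathcal C$, let $V_{k,z}(\omega)$ be the indicator that $\omega$ visits the closed ball $B(z,6r)$ during $J_k$. Set $\widehat M_k=\max_{z\in\mathcal Z}n^{-1}\sum_{j=1}^NV_{k,z}(\widehat X^j)$.

\begin{prop}\label{prop:mass}
There are constants $\kappa_5,\kappa_6$ such that, with $m=\kappa_5\ell^2/N$,
$$\E_\QQ\exp\Big(\frac n{\kappa_6\ell}\sum_{k=0}^{N-1}(\widehat M_k-m)_+\Big)\leq e.$$
\end{prop}

The third estimate holds under $\PP$. We prove it at the end of this section. Let $M_k=\sup\{M(s):s\in J_k,\ s<\tau\}$, with $\sup\emptyset=0$, so that $M_k\leq\ell^{-6}$. Let $\nu^i_t$ be the restriction to $\{q\leq2r^2\}$ of the measure
$$\frac1n\sum_{j\neq i}\int_0^t\delta_{(u,\,X^i_t-X^j_{t-u})}du,\qquad\text{and set}\qquad S^i_t=\int q^{-1-p/2}d\nu^i_t.$$

\begin{lemma}\label{lem:near}
We have
$$\mathcal N:=\E\sum_i\int_0^\tau|F^{i,\near}_t|^pdt\leq C\ell^4N\sum_{k=0}^{N-1}\E[M_k^2].$$
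Moreover, $\E\sum_i\int_0^\tau S^i_tdt\leq C\ell^4N^3$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:bernstein}]
We condition on the path $\widehat X^i=(x_t)_{t\leq T}$. Then $\Gamma^i(\widehat X)$ is the mean of $n$ independent copies of $\xi=D-\E D\in L^2(I;\R^2)$, where
$$D_t=\int_0^tH^\far_{t-s}(x_t-\bar X_s)ds.$$
All the bounds below are uniform in $(x_t)$.

\smallskip\noindent\textsc{Step 1: the variance.} We have $|H^\far_u|_{L^1}\leq Cu^{-1/2}$ and $|H^\far_u|_\infty\leq Cu^{-3/2}$. Since $\rho$ is bounded, $\E|D_t|\leq C$. For $t<t'$, we split the integral defining $D_{t'}$ at $s_0=(t+t')/2$, and we use the bound on the transition density for $s>s_0$. This gives
$$\E\big[|D_{t'}|\,\big|\,\mathcal F_t\big]\leq C\int_0^{s_0}(t'-s)^{-3/2}ds+C\int_{s_0}^{t'}(s-t)^{-1}(t'-s)^{-1/2}ds\leq C(t'-t)^{-1/2}.$$
Hence $\E[|D_t||D_{t'}|]\leq C|t-t'|^{-1/2}$. By Young's convolution inequality, for $|f|_{L^2(I)}\leq1$,
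$$\E\langle f,\xi\rangle^2\leq\E\langle f,D\rangle^2\leq C\int_I\int_I|f_t||f_{t'}||t-t'|^{-1/2}dt\,dt'\leq C|I|^{1/2}.$$

\noindent\textsc{Step 2: the envelope.} By \eqref{split} and the Cauchy-Schwarz inequality,
$$|D_t|^2\leq C\int_0^t\frac{du}{u+r^2}\int_0^t\big(t-s+r^2+\tfrac18|x_t-\bar X_s|^2\big)^{-2}ds.$$
It follows that $|D|^2_{L^2(I)}\leq C\ell\int_0^Tf(s,\bar X_s)ds$, where
$$f(s,y)=\int_s^T\big(t-s+r^2+\tfrac18|x_t-y|^2\big)^{-2}dt.$$
We have $f\leq r^{-2}$ and $|f(s,\cdot)|_{L^1}\leq C\ell$. Therefore
$$\E\Big[\int_s^Tf(t,\bar X_t)dt\,\Big|\,\bar X_s\Big]\leq1+C\ell\int_{r^2}^T\frac{du}u\leq C\ell^2,$$
and Khasminskii's lemma gives $\E\exp\big(|D|^2_{L^2(I)}/C\ell^3\big)\leq2$. After enlarging $C$, the same holds for $\xi$. Thus $\E|\bar\xi|\leq(\E|\xi|^2/n)^{1/2}\leq C\ell^{3/2}N^{-1/2}$. Taking the maximum of $n$ copies costs at most a factor $C\ell$, so we may take $B=C\ell^3$ in \eqref{adamczak}.

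\smallskip\noindent\textsc{Step 3.} If $y\leq\ell^{-4}$ and $|I|\geq\ell^{-2}$, then $y\ell^{-3}\geq\ell y^2\geq y^2|I|^{-1/2}$. The claim follows from \eqref{adamczak} and the first two steps.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mass}]
\textsc{Step 1.} Write $V_{k,z}=V_{k,z}(\bar X)$. The drift $v$ is bounded and $|J_k|\leq3r^2$. By the strong Markov property, once $\bar X$ has visited $B(z,6r)$ during $J_k$, it lies in $B(z,Cr)$ at time $t_{k+1}$ with conditional probability at least $\frac12$. The bounds on $\rho$ and on the transition density then give
$$\E[V_{k,z}]\leq Cr^2,\qquad\E[V_{k',z}\,|\,\mathcal F_{t_{k+1}}]\leq\frac{Cr^2}{t_{k'+1}-t_{k+1}}=\frac C{k'-k}\quad\text{for }k'\geq k+3.$$
Fix $\mathcal K\subset\{0,\ldots,N-1\}$ and points $(z_k)_{k\in\mathcal K}$, and let $Y=\sum_{k\in\mathcal K}V_{k,z_k}$. There is a constant $\kappa_6$ such that, for every $k$,
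$$\sum_{k'\in\mathcal K,\,k'\geq k}\E[V_{k',z_{k'}}\,|\,\mathcal F_{t_{k+1}}]\leq\tfrac12\kappa_6\ell.$$
We expand $Y^j$, order the indices and condition successively. This yields $\E[Y^j]\leq j!\,(\kappa_6\ell/2)^{j-1}\E[Y]$ for $j\geq1$. With $a=(\kappa_6\ell)^{-1}$, we obtain
$$\E[e^{aY}]\leq1+2a\E[Y]\leq\exp\big(Car^2\,\mathrm{Card}\,\mathcal K\big).$$

\noindent\textsc{Step 2.} The sum $\sum_k(\widehat M_k-m)_+$ is the maximum, over $\mathcal K$ and $(z_k)\in\mathcal Z^{\mathcal K}$, of
$$\sum_{k\in\mathcal K}\Big(n^{-1}\sum_jV_{k,z_k}(\widehat X^j)-m\Big).$$
We bound the exponential of this maximum by the sum of the exponentials. Independence under $\QQ$, Step 1 and $Nr^2=T$ give
$$\E_\QQ\exp\Big(an\sum_k(\widehat M_k-m)_+\Big)\leq\Big(1+\mathrm{Card}(\mathcal Z)\,e^{CaT-anm}\Big)^N.$$
Now $\mathrm{Card}(\mathcal Z)\leq CN^{11}$ and $anm\geq\kappa_5\ell/(2\kappa_6)$. For large $\kappa_5$, the right-hand side is at most $(1+N^{-1})^N\leq e$.
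\end{proof}

\subsubsection*{Completion of the proof of Theorem \ref{thm:main}}

\textsc{Step 1: the near field.} By Proposition \ref{prop:mass} and \eqref{DV},
\begin{equation}\label{excess}
\E\sum_k(\widehat M_k-m)_+\leq C\ell N^{-1}\big(\mathcal E(T)+1\big).
\end{equation}
Let $s\in J_k$ with $s\leq\tau$ and $s<\tau_4$. Then $|X^j_s-\widehat X^j_s|\leq N^{-2}\leq r$ and $|\widehat X^j_s|\leq N^5$ for all $j$. If some particles $X^j_s$ lie in a ball of radius $4r$, the corresponding $\widehat X^j_s$ lie in $B(z,6r)$ for some $z\in\mathcal Z$. Hence
\begin{equation}\label{compare}
M(s)\leq\widehat M_k.
\end{equation}
In particular $M_k\leq\widehat M_k\wedge\ell^{-6}$. Distinguishing the cases $M_k\leq2m$ and $M_k>2m$, we find $M_k^2\leq4m^2+2\ell^{-6}(\widehat M_k-m)_+$. Lemma \ref{lem:near} and \eqref{excess} now yield
\begin{equation}\label{nearcost}
\mathcal N\leq C\ell^8+C\ell^{-1}\mathcal E(T).
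\end{equation}

\noindent\textsc{Step 2: the far field.} Let $I=[s,s']$ with $|I|\geq\ell^{-2}$, and set
$$U^i=\big(|\Gamma^i(\widehat X)|_{L^2(I)}\wedge\ell^{-4}-\kappa_4\ell^{3/2}N^{-1/2}\big)_+.$$
This variable is $\mathcal F_{s'}$-measurable. Integrating the tail bound of Proposition \ref{prop:bernstein} gives
$$\E_\QQ\exp\Big(\frac{N(U^i)^2}{2\kappa_4|I|^{1/2}}\Big)\leq5.$$
By \eqref{DV}, $N\,\E[(U^i)^2]\leq2\kappa_4|I|^{1/2}(\mathcal E(s')+2)$. Since $\tau\leq\tau_3$, we have $|\Gamma^i(\widehat X)|_{L^2(0,\tau)}\leq\ell^{-4}$, and so
\begin{equation}\label{farcost}
\E\sum_i\int_I|\Gamma^i_t(\widehat X)|^2\one_{\{t<\tau\}}dt\leq2\kappa_4^2\ell^3+4\kappa_4|I|^{1/2}\big(\mathcal E(s')+2\big).
\end{equation}

\noindent\textsc{Step 3: subdivision of $[0,T]$.} Choose an integer $L$, independent of $N$, with $4\kappa_4(T/L)^{1/2}\leq\frac12$, and let $s_l=lT/L$. For $N\geq N_0$ we have $T/L\geq\ell^{-2}$. From \eqref{hbound}, \eqref{nearcost} and \eqref{farcost},
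$$\mathcal E(s_{l+1})-\mathcal E(s_l)\leq\tfrac12\mathcal E(s_{l+1})+C\ell^8+C\ell^{-1}\mathcal E(T).$$
Since $\mathcal E(0)=0$, iteration gives $\mathcal E(T)\leq C2^L\big(\ell^8+\ell^{-1}\mathcal E(T)\big)$. The quantity $\mathcal E(T)$ is finite, so for $N\geq N_0$
\begin{equation}\label{entropybound}
\mathcal E(T)\leq C\ell^8,\qquad\mathcal N\leq C\ell^8.
\end{equation}
This proves \eqref{main1}.

\smallskip\noindent\textsc{Step 4: the stopping time.} The event $\{\tau<T\}$ is contained in the union of the four events below. By \eqref{trunc} and \eqref{entropybound},
$$\PP(\tau=\tau_1)\leq N^2\,\E\sum_i|R^i_\tau|\leq e^3N^{-1}\mathcal N\leq C\ell^8N^{-1}.$$
On $\{\tau=\tau_2<\tau_4\}$, inequality \eqref{compare} gives $\widehat M_k\geq\ell^{-6}\geq2m$ for some $k$. By \eqref{excess} and Markov's inequality,
$$\PP(\tau=\tau_2<\tau_4)\leq C\ell^{15}N^{-1}.$$
The event $\{\tau=\tau_3\}$ is contained in $E=\{\max_i|\Gamma^i(\widehat X)|_{L^2(0,T)}\geq\ell^{-4}\}$. Proposition \ref{prop:bernstein} and a union bound give $\QQ(E)\leq e^{-w}$ with $w=N/(C\ell^8)$. Taking $\Theta=w\one_E$ in \eqref{DV}, we get
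$$\PP(\tau=\tau_3)\leq w^{-1}\big(\mathcal E(T)+\log2\big)\leq C\ell^{16}N^{-1}.$$
Finally, the drift of $X^i-R^i$ is bounded by $CN^3$. Assumption \ref{A1} gives $\E\sup_t|X^i_t-R^i_t|\leq CN^3$, and so $\PP(\tau=\tau_4)\leq CN^{-1}$. Altogether,
\begin{equation}\label{taubound}
\PP(\tau<T)\leq C\ell^{16}N^{-1},
\end{equation}
which proves \eqref{main2}.\qed

\subsubsection*{Proof of Lemma \ref{lem:near}}

Fix $k$. In Steps 2 and 3 we work on $\{\tau>t_k\}$, at times $t\in[t_k,t_{k+1}\wedge\tau)$. On this event, $n^{-1}\leq M_k\leq\ell^{-6}$.

\smallskip\noindent\textsc{Step 1: two test functions.} We have $\partial_uq=1$, $\Delta q=\frac12$ and $|\nabla q|^2\leq q/2$. Consequently,
\begin{align*}
(\partial_u+\Delta)q^{-p/2}&=-\tfrac p2q^{-1-p/2}\Big(\tfrac32-(1+\tfrac p2)\frac{|\nabla q|^2}q\Big)\leq-\tfrac14q^{-1-p/2},\\
\Delta q^{1-p/2}&=(1-\tfrac p2)q^{-p/2}\Big(\tfrac12-\tfrac p2\frac{|\nabla q|^2}q\Big)\geq\frac1{8\ell^2}q^{-p/2}.
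\end{align*}
Let $q_0(x)=q(0,x)$, and define
$$\phi(u,x)=q^{-p/2}\vartheta(q/r^2),\qquad\psi(x)=\ell^2q_0^{1-p/2}\vartheta(q_0/r^2).$$
These functions are smooth, nonnegative and supported in $\{q\leq2r^2\}$ and $\{q_0\leq2r^2\}$ respectively. On these sets,
\begin{align}
(\partial_u+\Delta)\phi&\leq-\tfrac14q^{-1-p/2}+Cr^{-4},&|\nabla\phi|&\leq Cq^{-(1+p)/2},\label{phi}\\
\Delta\psi&\geq\tfrac18q_0^{-p/2}-C\ell^2r^{-2},&|\nabla\psi|&\leq C\ell^2q_0^{(1-p)/2},\qquad\psi\leq C\ell^2.\label{psi}
\end{align}
We also introduce
$$\widetilde S^i_t=\frac1n\sum_{j\neq i}\big(q_0^{-p/2}\one_{\{q_0\leq2r^2\}}\big)(X^i_t-X^j_t),\qquad Z^i_t=S^i_t+\widetilde S^i_t.$$

\noindent\textsc{Step 2: interpolation.} If $q(u,x)\leq2r^2$, then $|x|\leq4r$ and $t-u\in J_k$. For each $u$, at most $nM_k$ indices $j$ therefore contribute to $\nu^i_t$. Since $q\leq a^2$ forces $u\leq a^2$, we get
$$\nu^i_t(q\leq a^2)\leq M_ka^2\qquad\text{for all }a>0.$$
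Let $\gamma\in\{1,p-1\}$. We split the next integral at $q=a^2$, and we sum over dyadic shells above this level:
$$\int q^{-1-\gamma/2}d\nu^i_t\leq a^{p-\gamma}S^i_t+CM_ka^{-\gamma}.$$
Choosing $a^p=M_k/S^i_t$ (there is nothing to prove if $S^i_t=0$) gives
\begin{equation}\label{interp}
\int q^{-1-\gamma/2}d\nu^i_t\leq CM_k^{1-\gamma/p}(S^i_t)^{\gamma/p}.
\end{equation}
With $\gamma=1$, and because $M_k^{p-1}\leq n^{1/\ell}M_k\leq eM_k$,
\begin{equation}\label{Fnear}
|F^{i,\near}_t|\leq CM_k^{1-1/p}(S^i_t)^{1/p},\qquad|F^{i,\near}_t|^p\leq CM_kS^i_t.
\end{equation}
Next, let
$$Y^i_t=\int\nabla\phi\,d\nu^i_t-\frac{10}n\sum_{j\neq i}\nabla\psi(X^i_t-X^j_t).$$
We apply \eqref{phi} and \eqref{interp} with $\gamma=p-1$ to the first term. To the second we apply \eqref{psi} and H\"older's inequality. This gives
\begin{equation}\label{Ybound}
|Y^i_t|\leq C\ell^2M_k^{1/p}(Z^i_t)^{1-1/p}.
\end{equation}
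By \eqref{restbound}, \eqref{Fnear}, \eqref{Ybound} and Young's inequality,
\begin{equation}\label{absorb}
|Y^i_t||F^i_t|\leq C\ell^2M_kZ^i_t+C\ell^2r^{-1}M_k^{1/p}(Z^i_t)^{1-1/p}\leq\tfrac18Z^i_t+C\ell^4r^{-2}M_k.
\end{equation}
The last step uses $C\ell^2M_k\leq C\ell^{-4}\leq\frac1{16}$. This is where smallness of the local mass replaces smallness of $\chi$.

\smallskip\noindent\textsc{Step 3: It\^o's formula.} Define
$$\Phi^i_t=\int\phi\,d\nu^i_t=\frac1n\sum_{j\neq i}\int_0^t\phi(t-s,X^i_t-X^j_s)ds,\qquad\Psi_t=\frac1{Nn}\sum_i\sum_{j\neq i}\psi(X^i_t-X^j_t).$$
We have $0\leq\Phi^i_t\leq M_k\int_0^{2r^2}u^{-p/2}du\leq C\ell M_k$ and $0\leq\Psi_t\leq C\ell^2M_k$. By continuity, these bounds also hold at time $t_{k+1}\wedge\tau$.

The process $\Phi^i_t$ is obtained by evaluating at $X^i_t$ an adapted field that is $C^1$ in time and $C^2$ in space. It\^o's formula therefore applies. Using \eqref{phi}, the bound $2r^2M_k$ on the total mass of $\nu^i_t$, and $\phi(0,\cdot)\leq q_0^{-p/2}\one_{\{q_0\leq2r^2\}}$, we find
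$$d\Phi^i_t\leq\big(\widetilde S^i_t-\tfrac14S^i_t+Cr^{-2}M_k\big)dt+\Big(\int\nabla\phi\,d\nu^i_t\Big)\cdot dX^i_t.$$
Since $\psi$ is even, \eqref{psi} gives in the same way
$$d\Psi_t\geq\Big(\frac1{4N}\sum_i\widetilde S^i_t-C\ell^2r^{-2}M_k\Big)dt+\frac2{Nn}\sum_i\sum_{j\neq i}\nabla\psi(X^i_t-X^j_t)\cdot dX^i_t.$$
Combining the two inequalities,
$$d\Big(\frac1N\sum_i\Phi^i_t-5\Psi_t\Big)\leq\Big(-\frac1{4N}\sum_iZ^i_t+C\ell^2r^{-2}M_k\Big)dt+\frac1N\sum_iY^i_t\cdot\big(F^i_tdt+\sqrt2\,dW^i_t\big).$$
We integrate over $[t_k\wedge\tau,t_{k+1}\wedge\tau]$, which has length at most $r^2$, and we use \eqref{absorb}. With
$$\mathcal A_k=\frac1N\sum_i\int_{t_k\wedge\tau}^{t_{k+1}\wedge\tau}Z^i_tdt,\qquad\mathcal M_k=\frac{\sqrt2}N\sum_i\int_{t_k\wedge\tau}^{t_{k+1}\wedge\tau}Y^i_t\cdot dW^i_t,$$
we obtain
\begin{equation}\label{slice}
\mathcal A_k\leq C\ell^4M_k+8\mathcal M_k\qquad\text{almost surely}.
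\end{equation}
On $\{\tau\leq t_k\}$ this is trivially true, since $\mathcal A_k=\mathcal M_k=0$.

\smallskip\noindent\textsc{Step 4: taking expectations.} All the integrands are bounded because $\eps>0$. The exponents $2/p-1$ and $2-2/p$ are nonnegative and add up to $1$, so \eqref{Ybound} implies $|Y^i_t|^2\leq C\ell^4M_k(M_k+Z^i_t)$. By It\^o's isometry,
$$\E[\mathcal M_k^2]\leq C\ell^4N^{-1}\big(\E[M_k^2]+\E[M_k\mathcal A_k]\big).$$
We multiply \eqref{slice} by $M_k$ and use $2M_k\mathcal M_k\leq M_k^2+\mathcal M_k^2$. Then
$$\E[M_k\mathcal A_k]\leq C\ell^4\E[M_k^2]+C\ell^4N^{-1}\E[M_k\mathcal A_k].$$
For $N\geq N_0$ the last term can be absorbed, and $\E[M_k\mathcal A_k]\leq C\ell^4\E[M_k^2]$. By \eqref{Fnear}, $\mathcal N\leq CN\sum_k\E[M_k\mathcal A_k]$, which proves the first claim. The second follows from $\mathcal A_k\leq nM_k\mathcal A_k$ and $M_k\leq1$.\qed

\subsection{Proof of Corollaries \ref{cor:chaos} and \ref{cor:kde}}

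We use only \eqref{main1}, \eqref{main2} and the exchangeability of $\widehat X$. Relative entropy with respect to a product measure is superadditive. Applying this to $\lfloor N/k\rfloor\geq N/2k$ disjoint blocks gives
$$\Ent\big(\mathcal L(\widehat X^1,\ldots,\widehat X^k)\,|\,\bar P^{\otimes k}\big)\leq2\kappa_1k\ell^8N^{-1}.$$
By \eqref{main2}, replacing $X$ by $\widehat X$ in Corollary \ref{cor:chaos} costs at most $N^{-2}+2\kappa_1\ell^{16}N^{-1}\leq C\ell^4N^{-1/2}$. Pinsker's inequality then gives the first bound.

Now let $\varphi:\mathcal C\to\R$ be bounded by $B$, with variance at most $\sigma^2$ under $\bar P$. Set $\zeta=N^{-1}\sum_i\varphi(\widehat X^i)-\int\varphi\,d\bar P$. For $0<a\leq(2B)^{-1}$, the inequality $e^y\leq1+y+y^2$, valid for $|y|\leq1$, shows that $e^{aN|\zeta|}$ has expectation at most $2e^{Na^2\sigma^2}$ under $\bar P^{\otimes N}$. The entropy inequality and \eqref{main1} give
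$$\E|\zeta|\leq\frac{C\ell^8}{aN}+a\sigma^2.$$
For the second bound of Corollary \ref{cor:chaos}, we may assume $\ell^4N^{-1/2}\leq\frac12$, and we take $a=\ell^4N^{-1/2}$.

For Corollary \ref{cor:kde}, we may assume $\eta\geq\ell^4N^{-1/2}$, the bound being trivial otherwise. Take $\varphi(\omega)=K_\eta(x-\omega_t)$, so that $B$ and $\sigma^2$ are at most $C\eta^{-2}$, with $C$ now depending on $K$. The choice $a=\eta\ell^4N^{-1/2}/(2C)$ is admissible and gives $\E|\zeta|\leq C\ell^4(N\eta^2)^{-1/2}$. Replacing $\widehat X$ by $X$ changes the truncated error by at most $C\eta^{-3}N^{-2}+\kappa_1\ell^{16}N^{-1}$, which is of smaller order.\qed

\subsection{Proof of Theorem \ref{thm:nocutoff}}

Fix $N\geq N_0$; smaller values are trivial, with $\tau=0$ in (i). We write $X^\eps$, $\widehat X^\eps$, $\tau^\eps$ and $q_\eps$ to display the cutoff, and $C_N$ for constants that do not depend on $\eps$.

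By \eqref{main1}, the laws of $\widehat X^\eps$ are tight. Relative entropy is lower semicontinuous, and the event in \eqref{main2} is open. Hence \eqref{main1}, \eqref{main2} and exchangeability pass to any joint limit in law of $(X^\eps,\widehat X^\eps)$. The two corollaries follow as above. This proves (ii).

For (i), take $H^\eps_u=H^0_{u+\eps}$ and $b^\eps=b^0$. By \eqref{restbound} and \eqref{entropybound}, $\E\int_0^{\tau^\eps}|F^i_t|^pdt\leq C_N$, with $p\geq\frac32$. The family $(X^\eps_{\cdot\wedge\tau^\eps},\widehat X^\eps,W,\tau^\eps)$ is therefore tight. By Skorokhod's representation theorem, we may assume that it converges almost surely along a subsequence to some $(X,\widehat X,W,\tau)$. On $\{\tau^\eps=T\}$, the stopped process is within $N^{-2}$ of $\widehat X^\eps$. The event $\{\tau<T\}$ is open. So \eqref{taubound}, \eqref{main1} and \eqref{main2} hold in the limit.

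For each $\eps$, the increments of $W$ after time $t$ are independent of $(X^\eps_{s\wedge\tau^\eps},W_s,s\wedge\tau^\eps)_{s\leq t}$. This property is preserved in the limit. Thus $W$ is a Brownian motion, and $\tau$ a stopping time, in the usual augmentation of the filtration generated by $(X_s,W_s,s\wedge\tau)$.

It remains to pass to the limit in the interaction. For each $a>0$, the contribution of time lags $u>a$ converges almost surely, by the uniform convergence in Assumption \ref{A3}. For the remaining lags, let $a\leq r^4\wedge1$, and split according to whether $q_\eps>\sqrt a$ or not:
$$\frac1n\sum_{j\neq i}\int_0^{a\wedge t}q_\eps\big(u,X^{\eps,i}_t-X^{\eps,j}_{t-u}\big)^{-3/2}du\leq a^{1/4}+a^{(p-1)/4}S^i_t.$$
By Lemma \ref{lem:near}, the integral of the left-hand side over $[0,\tau^\eps]$ has expectation at most $C_Na^{1/8}$. By Fatou's lemma, the same bound holds for the limit, with $\eps=0$. Since $|H^0_u(x)|\leq C(u+|x|^2)^{-3/2}$, the integrals in \eqref{system} converge absolutely on $[0,\tau]$. Letting $\eps\to0$ and then $a\to0$ shows that \eqref{system} holds on $[0,\tau]$.\qed

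\end{document}
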